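\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\pd}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\jx}{\langle x\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\av}{av}
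\DeclareMathOperator{\supp}{supp}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Universality of vortex reconnection]{Universality of vortex reconnection in the three dimensional Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a viscous fluid can run through any finite sequence of vortex topologies. Given vorticity fields on $\TT^3$ or $\RR^3$ and a sequence of times, we construct a global smooth solution of the Navier--Stokes equations, of prescribed initial energy, whose vorticity at those times agrees with the given fields up to volume-preserving diffeomorphisms, a constant factor and an arbitrarily small error. If the times are left free, no factor is needed and the solution can be taken close to any given one. On the torus one can then prescribe the entire reconnection process, as an arbitrary path of vorticity fields without zeros. We also show that a generic periodic datum of regularity below $H^{1/2}$ produces all topologies, for every viscosity. The exponent $1/2$ is sharp.
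\end{abstract}
\maketitle

\section{Introduction}

In an ideal fluid, the vorticity $\om:=\curl u$ at any time is the image of the initial vorticity under a volume-preserving diffeomorphism. Hence the vortex lines (the integral curves of $\om(\cdot,t)$) and the vortex tubes (solid tori whose boundary is made of vortex lines) keep their knot and link types while the solution is smooth. Viscosity removes this constraint. A solution of the Navier--Stokes equations
\[
\pd_tu+(u\cdot\nabla)u-\nu\De u=-\nabla P\,,\qquad \Div u=0\,,\qquad u(\cdot,0)=u_0
\]
is said to undergo vortex reconnection when the topology of its vortex lines changes. For knotted vortices, this has been observed in the laboratory~\cite{KI}.

The first rigorous examples are due to Enciso, Luc\`a and Peralta-Salas~\cite{ELP}. Given times $0=T_0<\dots<T_n$, they found a global solution on $\TT^3=(\RR/2\pi\ZZ)^3$, of any initial energy, which has a prescribed collection of knotted lines and tubes inside a tiny ball at each $T_k$ with $k$ odd, and no contractible lines or tubes when $k$ is even. Their argument superposes Beltrami fields and uses the fundamental group of the torus. On $\RR^3$, Ciampa and Luc\`a~\cite{CL} constructed small solutions of finite energy in which a zero of the vorticity is created. Luc\`a and Pe\~na~\cite{LP} obtained large solutions of this kind for magnetohydrodynamics, and pointed out that the corresponding problem for large Navier--Stokes flows on $\RR^3$ was open.

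Each of these works detects reconnection through one topological feature of a special family of fields. Our aim is to prescribe the whole vorticity field, with no restriction on its topology.

Let $\Omega$ be $\TT^3$ or $\RR^3$. Periodic velocities will have zero mean, and the viscosity $\nu>0$ is fixed unless we say otherwise. We denote by $\cD$ the group of diffeomorphisms of $\Omega$ that are isotopic to the identity through compactly supported volume-preserving diffeomorphisms. They act on vorticities by $\Phi^*v:=(D\Phi)^{-1}\,v\circ\Phi$. This action preserves the topology of the vortex lines, as well as the volumes and circulations of the tubes.

The fields that we prescribe belong to
\[
\cV:=\{\curl(A_*+B):B\in C^\infty_c(\Omega,\RR^3)\}\,.
\]
On $\TT^3$ we take $A_*:=0$, so $\cV$ consists of all smooth vorticities. On $\RR^3$, $A_*$ is any fixed field (possibly zero) such that
\begin{equation}\label{tail}
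|\nabla^jA_*|\leq C_j\jx^{-3-j}\qquad\text{for all }j\,.
\end{equation}
Here $\jx:=(1+|x|^2)^{1/2}$ on $\RR^3$ and $\jx:=1$ on $\TT^3$. Errors are measured with the norms
\[
|\rho|_{a,m}:=\sum_{j\leq m}\sup_x\,\jx^a|\nabla^j\rho(x)|\,,\qquad \|\rho\|_r:=|\rho|_{5,0}+|\nabla\rho|_{6,r-1}\,.
\]
Thus $\|\cdot\|_r$ is the $C^r$ norm on the torus, while on $\RR^3$ it also controls the vortex lines near infinity. In all the statements below, $r\geq1$ and $\de>0$ are arbitrary.

\begin{theorem}\label{T1}
Let $v_0,\dots,v_n\in\cV$, $0=T_0<T_1<\dots<T_n$ and $M>0$. There are a global smooth solution of the Navier--Stokes equations on $\Omega$ with $\|u_0\|_{L^2}=M$, a constant $c>0$ and $\Phi_0,\dots,\Phi_n\in\cD$ such that
\begin{equation}\label{main}
\|c^{-1}\,\Phi_k^*\,\om(\cdot,T_k)-v_k\|_r<\de\qquad\text{for }0\leq k\leq n\,.
\end{equation}
These inequalities persist under small changes of the times, and under perturbations of $u_0$ that are supported in a fixed compact set and small in $C^{r+2}$.
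\end{theorem}

So any structurally stable property of $v_k$ holds for the fluid at time $T_k$. This includes properties asserting that some structure is absent from the whole domain. The error cannot be removed: the vorticity is analytic for $t>0$, whereas a nonzero $v_k$ may vanish on an open set. For knots and links we obtain the following.

\begin{corollary}\label{C.knots}
Let $T_k$ and $M$ be as above and let $g\geq1$. For each odd $k\leq n$, let $\cS_k\subset\Omega$ be a finite union of pairwise disjoint smooth closed curves and solid tori. There is a global smooth solution with $\|u_0\|_{L^2}=M$ such that:
\begin{enumerate}
\item For odd $k$, at time $T_k$ it has a set of vortex lines and tubes isotopic to $\cS_k$. The volumes of the tubes differ from those in $\cS_k$ by less than $\de$.
\item For even $k$ and $\Omega=\TT^3$, at time $T_k$ it has no contractible vortex lines or tubes.
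\item For even $k$ and $\Omega=\RR^3$, at time $T_k$ none of its closed vortex lines or tubes is a nontrivial knot of genus at most $g$.
\end{enumerate}
These properties are stable in the sense of Theorem~\ref{T1}.
\end{corollary}

On the torus this recovers the cascade of \cite[Theorem 1.1]{ELP}, now with tubes that may be non-contractible or fill almost all the volume. On $\RR^3$ it shows that any nontrivial knot can be created and destroyed at prescribed times with finite energy.

When the times are left free, the factor $c$ disappears and reconnection occurs near every flow. Let us fix $3<p<\infty$ and $0\leq\beta<\frac12$, and set
\[
Y:=L^p(\Omega)\cap H^\beta(\Omega)\,.
\]
We write $Y_\sigma$ for the divergence-free fields in $Y$, of zero mean if $\Omega=\TT^3$.

\begin{theorem}\label{T2}
Let $\bar u_0\in Y_\sigma$ and $v_0,\dots,v_n\in\cV$. There are a smooth datum with $\|u_0-\bar u_0\|_Y<\de$ and times $0=T_0<\dots<T_n<\de$ for which \eqref{main} holds with $c=1$. If the solution with datum $\bar u_0$ is global, so is $u$.
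\end{theorem}

\begin{remark}
On $\RR^3$, one can take for $\bar u_0$ any large axisymmetric test field without swirl, whose solution is global~\cite{UY}, and for $v_k$ the fields in the proof of Corollary~\ref{C.knots}. Since $Y\subset L^3\subset\dot B^{-1}_{\infty,\infty}$, this gives global solutions that create and destroy knots and whose data are large in every critical space. This answers the question in~\cite{LP}.
\end{remark}

The next result prescribes how the fluid passes from one topology to another.

\begin{theorem}\label{T3}
Let $\Omega=\TT^3$ and $\bar u_0\in Y_\sigma$. Let $v:[0,1]\to\cV$ be a path of fields without zeros, continuous in the $C^\infty$ topology. There are a smooth datum with $\|u_0-\bar u_0\|_Y<\de$, a time $T<\de$, an increasing homeomorphism $s:[0,T]\to[0,1]$ and a continuous path $\Phi_t\in\cD$ such that
\[
\|\Phi_t^*\,\om(\cdot,t)-v(s(t))\|_r<\de\qquad\text{for all }t\in[0,T]\,.
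\]
If the solution with datum $\bar u_0$ is global, so is $u$.
\end{theorem}

Finally, one datum can produce all topologies, whatever the viscosity. Recall that data in $Y_\sigma$ give rise to unique local solutions, which are smooth for $t>0$.

\begin{theorem}\label{T4}
Let $\Omega=\TT^3$. For every $u_0$ in a residual subset of $Y_\sigma$, every $\nu>0$ and every $v\in\cV$, there are positive times $t_j\to0$ and $\Phi_j\in\cD$ such that $\Phi_j^*\,\om(\cdot,t_j)\to v$ in $C^\infty$. No datum in $H^{1/2}$ has this property.
\end{theorem}

In particular, such a solution creates and destroys every contractible link of vortex lines and tubes infinitely many times.

Let us describe the idea of the proofs. Add to the velocity a polarized wave of frequency $\la$ and amplitude $\la^{-1/2}$. The vortex lines then coil rapidly and, on average, drift by an amount of order one. Once the coils are straightened by a diffeomorphism, the drift becomes a smooth correction to the vorticity, which we can choose. The wave itself is small in $Y$, and viscosity erases it in a time of order $\la^{-2}$, up to a logarithm. Hence the topology can be changed at will by perturbations that the later evolution hardly notices.

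A drift of this kind is familiar from the Lagrangian-mean theories of Soward~\cite{Soward} and Andrews and McIntyre~\cite{AM}, and we remove the oscillations by the classical method of successive averaging (see e.g.~\cite{Neishtadt}). Rapidly oscillating volume-preserving diffeomorphisms were used in~\cite{EPP} to construct H\"older steady Euler flows of prescribed topology. The idea of letting higher frequencies govern earlier times comes from~\cite{ELP}.

The paper is organized as follows. Section~\ref{S.osc} computes the drift and shows that all topologies are dense in $Y$. Section~\ref{S.stab} contains the stability estimates. Theorem~\ref{T1} and its corollary are proved in Section~\ref{S.times}, Theorems~\ref{T2} and~\ref{T4} in Section~\ref{S.near}, and Theorem~\ref{T3} in Section~\ref{S.path}. In Section~\ref{S.concl} we discuss what remains open.

\section{Oscillating fields with vorticity of prescribed topology}\label{S.osc}

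Velocities and vector potentials will be pulled back as 1-forms, $\Phi^*A:=(D\Phi)^T A\circ\Phi$, so that $\Phi^*\curl A=\curl\Phi^*A$ whenever $\det D\Phi=1$. For $v\in\cV$ we let $\cU(v)=\cU(v,r,\de)$ be the set of smooth curls $w$ such that $\|\Phi^*w-v\|_r<\de$ for some $\Phi\in\cD$. This set is invariant under $\cD$. It is open for $\|\cdot\|_r$, because each $\Phi^*$ is bounded in this norm.

In what follows $\ep>0$ is small and $\la:=\ep^{-2}$ is an integer. A \emph{profile} is a smooth function $F(x,\theta)$ on $\Omega\times\TT$, and we write
\[
[F](x):=F(x,\la x_3)\,.
\]
The mean of $F$ in $\theta$ is denoted by $\av F$. If it vanishes, $\pd_\theta^{-1}F$ is the primitive of zero mean.

\begin{proposition}\label{P.normal}
Let $A$ be a smooth field and $w:=\curl A$. Suppose that $w_3\neq0$ on a compact set $K$. Let $b$ be a vector profile supported in $K\times\TT$ with $\av b=0$, and set
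\begin{equation}\label{drift}
a:=\frac{\av(b_2\,\pd_\theta b_1)}{w_3}\,.
\end{equation}
For small $\ep$ there is $\Phi\in\cD$, equal to the identity outside $K$, such that
\begin{gather}
\|\Phi^*\curl(A+\ep[b])-\curl(A+a\,e_3)\|_r\leq C\ep\,,\label{nf1}\\
\|\Phi^*\rho\|_r\leq C\ep^{-L}\|\rho\|_r\qquad\text{for all }\rho\,.\label{nf2}
\end{gather}
The exponent $L$ depends only on $r$. The constant $C$ and the threshold for $\ep$ are uniform when the derivatives of each order of $A$, $b$ and $1/w_3$ stay bounded on $K$. The map $\Phi$ depends continuously on $(A,b)$, and $\Phi=\id$ if $b=0$.
\end{proposition}

\begin{proof}
In this proof $O(\ep^j)$ denotes a profile $F$ supported in $K\times\TT$, all of whose derivatives in $(x,\theta)$ are bounded by multiples of $\ep^j$, or the corresponding field $[F]$. We write $\equiv$ for equality modulo gradients.

Let us first show how to pass from $A+\ep^j[b]$, with $j\geq1$, to an oscillation of size $\ep^{j+1}$. Consider the divergence-free field
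\[
X:=\ep^{j+2}\curl\Big[\frac{\pd_\theta^{-1}b}{w_3}\Big]=\ep^j[\eta]+\ep^{j+2}[\zeta]\,,
\]
where $\eta:=(e_3\times b)/w_3$ and $\zeta:=\curl_x(\pd_\theta^{-1}b/w_3)$. Since $\eta_3=0$, its flow $\Phi_s$ is the restriction to $\{\theta=\la x_3\}$ of the flow of
\[
\dot x=\ep^j\eta+\ep^{j+2}\zeta\,,\qquad\dot\theta=\ep^j\zeta_3
\]
on $\Omega\times\TT$, whose right hand side is $O(\ep^j)$. Therefore, for $0\leq s\leq1$ and $F=O(1)$,
\[
\Phi_s=\id+s\ep^j[\eta]+O(\ep^{j+1})\,,\qquad[F]\circ\Phi_s=[F]+O(\ep^j)\,.
\]
As $\nabla[G]=[\nabla_xG]+\ep^{-2}[\pd_\theta G]\,e_3$, it follows that any vector profile $F=O(1)$ satisfies
\begin{equation}\label{pull}
\Phi_s^*[F]=[F]+O(\ep^j)+\big(s\ep^{j-2}[F\cdot\pd_\theta\eta]+O(\ep^{j-1})\big)e_3\,.
\end{equation}

By Cartan's formula,
\[
\Phi_1^*A\equiv A+\int_0^1\Phi_s^*(w\times X)\,ds\,,\qquad w\times X=\ep^j\Big[-b+\frac{w\cdot b}{w_3}\,e_3\Big]+O(\ep^{j+2})\,.
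\]
We apply \eqref{pull} to this integrand and to $\Phi_1^*(\ep^j[b])$. The terms $\pm\ep^j[b]$ cancel, and we get
\[
\Phi_1^*(A+\ep^j[b])\equiv A+\Big(\tfrac12\ep^{2j-2}[b\cdot\pd_\theta\eta]+O(\ep^j)\Big)e_3+O(\ep^{j+1})\,.
\]
For a scalar profile $G$ one has
\[
[G]\,e_3\equiv(\av G)\,e_3-\ep^2\big[\nabla_x\pd_\theta^{-1}(G-\av G)\big]\,.
\]
Moreover $\frac12\av(b\cdot\pd_\theta\eta)$ is the function $a$ in \eqref{drift}, and $2j\geq j+1$. Splitting the last error term into its mean and the rest, we conclude that
\begin{equation}\label{step}
\Phi_1^*(A+\ep^j[b])\equiv A+\ep^{2j-2}a\,e_3+\ep^jA'+\ep^{j+1}[b']\,,
\end{equation}
where $A'$ and $b'$ are $O(1)$, $A'$ does not depend on $\theta$, and $\av b'=0$.

We now use \eqref{step} successively for $j=1,\dots,2r+2$, each time with the new mean part and the new profile. After the first step the mean part is $A+a\,e_3+O(\ep)$, and the later steps change it by $O(\ep^2)$. Since $(\curl(a\,e_3))_3=0$, the third component of its curl stays away from zero on $K$, so the iteration is legitimate. The final oscillation is $O(\ep^{2r+3})$, so its curl has $C^r$ norm at most $C\ep$. This proves \eqref{nf1}, with $\Phi$ the composition of the $2r+2$ time-one maps. Each of them has $C^{r+1}$ norm at most $C\ep^{-2r-2}$ on $K$, which gives \eqref{nf2}. The last assertions are clear from the construction.
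\end{proof}

The following consequence is the key to Theorems~\ref{T1}, \ref{T2} and~\ref{T4}. From now on $Q$ is an open ball if $\Omega=\RR^3$, and $Q:=\TT^3$ otherwise. The Leray projector (onto fields of zero mean, on the torus) is denoted by $\PP$.

\begin{theorem}\label{T.dense}
For any $v\in\cV$, the set
\[
\cG:=\{B\in C_c^\infty(Q,\RR^3):v+\curl B\in\cU(v)\}
\]
is dense in $C_c^\infty(Q,\RR^3)$ for the norm of $Y$. Consequently, the smooth velocities with vorticity in $\cV\cap\cU(v)$ are dense in $Y_\sigma$.
\end{theorem}

\begin{proof}
Let $\overline\cG$ be the closure of $\cG$ in $C_c^\infty(Q,\RR^3)$ for the norm of $Y$. We claim that $B+a\,e_i\in\overline\cG$ for all $B\in\cG$, $a\in C_c^\infty(Q)$ and $i=1,2,3$. This implies $\overline\cG+a\,e_i\subset\overline\cG$, and the first assertion follows because $0\in\cG$. By symmetry we may take $i=3$.

Choose finitely many $B_l\in C_c^\infty(Q,\RR^3)$ such that the functions $(\curl B_l)_3$ have no common zero near $\supp a$. By the parametric Sard theorem, after adding to $B$ an arbitrarily small linear combination of them we may assume that $0$ is a regular value of
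\[
h:=(v+\curl B)_3
\]
near $\supp a$. We still have $B\in\cG$, since $\cU(v)$ is open.

Let $\chi_0\in C_c^\infty(\RR)$ equal $1$ near $0$. As $\kappa\to0$, the function $a\,\chi_0(h/\kappa)$ has norm at most $C\kappa^{1/p}$ in $L^p$, $C\kappa^{1/2}$ in $L^2$ and $C\kappa^{-1/2}$ in $H^1$. Since $\beta<\frac12$, it tends to $0$ in $Y$. Subtracting it from $a$, we may thus assume that $h\neq0$ on $\supp a$.

Take $\chi\in C_c^\infty(Q\cap\{h\neq0\})$ equal to $1$ on $\supp a$, and set
\[
b:=-2ah\sin\theta\;e_1+\chi\cos\theta\;e_2\,.
\]
Then $\av(b_2\,\pd_\theta b_1)=-ah$. We apply Proposition~\ref{P.normal} to a potential of $v+\curl(B+a\,e_3)$, a field whose third component is $h$. It yields $\Phi\in\cD$ with
\[
\big\|\Phi^*\big(v+\curl(B+a\,e_3+\ep[b])\big)-(v+\curl B)\big\|_r\leq C\ep\,.
\]
As $\cU(v)$ is open and invariant, $B+a\,e_3+\ep[b]\in\cG$ for small $\ep$. Since $\|\ep[b]\|_Y\leq C\ep^{1-2\beta}$, the claim follows.

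For the last assertion, write $v=\curl A$ with $A-A_*\in C_c^\infty$. Given $\bar u_0\in Y_\sigma$, approximate $\bar u_0-A$ in $Y$ by a test field, and this in turn by some $B\in\cG$, for a large enough $Q$. Then $\PP(A+B)$ is close to $\bar u_0$, since $\PP$ is bounded on $Y$.
\end{proof}

\section{A stability result in weighted norms}\label{S.stab}

By a smooth solution on $[0,T]$ we mean one that is continuous in time with values in every $H^m$. We use the following standard facts \cite{FK,Kato,Giga}.

A datum in $Y_\sigma$ has a unique mild solution. On a time interval whose length depends only on $\nu$, $p$ and a bound for $\|u_0\|_{L^p}$, it exists and satisfies
\begin{equation}\label{Lp}
\|\nabla^ju(t)\|_{L^\infty}\leq C_j\,t^{-\frac3{2p}-\frac j2}\,.
\end{equation}
On compact intervals of existence the solution depends continuously on the datum, in $L^2\cap L^p$ and in $H^m$ for $m\geq1$. At positive times it depends continuously in $C^\infty$ on the datum in $L^2\cap L^p$. Data that are small in $L^3$ have global solutions. A global solution satisfies $\int_0^\infty\|u\|_{L^3}^4\,dt<\infty$ by the energy inequality, so it is small in $L^3$ at some time. Hence the data with global solutions form an open subset of $Y_\sigma$.

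We also need two elementary kernel bounds. For $t$ in a bounded interval,
\begin{equation}\label{heat}
|e^{t\De}F|_{a,m}+t^{1/2}|\nabla e^{t\De}F|_{a,m}\leq C|F|_{a,m}\,,
\end{equation}
and the Biot--Savart law, whose kernel is $O(|x|^{-2})$, gives
\begin{equation}\label{BS}
|u|_{2,m}\leq C|\om|_{4,m}\,.
\end{equation}
In particular, the velocity of a field in $\cV$ belongs to every $H^m$.

\begin{lemma}\label{L.weight}
Let $u$ be a smooth solution on $[0,T]$ with $\om(0)=cw$, where $w\in\cV$ and $c>0$. Then
\[
|\om(t)|_{4,m}\leq Cc\,,\qquad|\om(t)-c\,e^{\nu t\De}w|_{6,m}\leq Cc^2\,,
\]
where $C$ depends only on $m,\nu,T,w$ and a bound for $\sup_t\|u(t)\|_{C^m}$. Furthermore, $t\mapsto\om(t)$ is Lipschitz for each norm $|\cdot|_{6,m}$.
\end{lemma}

\begin{proof}
Given $u$, the vorticity is the only bounded solution of the linear equation
\begin{equation}\label{duhamel}
\om(t)=c\,e^{\nu t\De}w+\int_0^t\curl e^{\nu(t-s)\De}(u\times\om)(s)\,ds\,.
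\end{equation}
By \eqref{heat}, its Picard iterates converge in the norm $|\cdot|_{4,m}$, which gives the first bound. Then \eqref{BS} yields $|u\times\om|_{6,m}\leq Cc^2$, and the second bound follows from \eqref{duhamel}. Since $|\De w|_{6,m}<\infty$ by \eqref{tail}, these bounds show that $\pd_t\om=\nu\De\om+\curl(u\times\om)$ is bounded in $|\cdot|_{6,m}$.
\end{proof}

\begin{theorem}\label{T.stab}
Let $\bar u$ be a solution on $[0,T]$ as in Lemma~\ref{L.weight}. Let $q_N\to1$, and let $B_N\in C_c^\infty(Q,\RR^3)$ tend weakly to $0$ in $L^{12}$. For large $N$, the solution $u_N$ with datum $q_N(\bar u(0)+\PP B_N)$ is smooth on $[0,T]$, and
\[
|q_N^{-1}\om_N(t)-\bar\om(t)|_{6,m}\to0\qquad\text{for all }m\text{ and }t\in(0,T]\,.
\]
If $\bar u$ is global, so is $u_N$ for large $N$.
\end{theorem}

\begin{proof}
The data are bounded in $L^{12}$. Hence the solutions exist on a common interval $[0,t_1]$, where they satisfy \eqref{Lp} with $p=12$. By Lemma~\ref{L.weight}, the field $\rho:=q_N^{-1}\om_N-\bar\om$ has finite norms $|\cdot|_{6,m}$. It solves
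\[
\pd_t\rho-\nu\De\rho=\curl\big(u_N\times\rho+(u_N-\bar u)\times\bar\om\big)\,,
\]
and \eqref{BS} gives $|u_N-\bar u|_{2,m}\leq C|\rho|_{6,m}+C|q_N-1|$. Therefore
\begin{multline}\label{gron}
|\rho(t)|_{6,m}\leq|e^{\nu(t-t_0)\De}\rho(t_0)|_{6,m}\\
+C\int_{t_0}^t(t-s)^{-\frac12}\Big((1+\|u_N(s)\|_{C^m})\,|\rho(s)|_{6,m}+|q_N-1|\Big)ds\,.
\end{multline}

Take first $m=0$ and $t_0=0$. The first term on the right is $|e^{\nu t\De}\curl B_N|_{6,0}$. Since $B_N$ is supported in $Q$, this is at most $Ct^{-5/8}$. By compactness, it tends to $0$ uniformly for $t$ away from $0$. So it tends to $0$ after multiplying by $t^{3/4}$ and taking the supremum over $(0,t_1]$. On the other hand, $\|u_N(s)\|_{L^\infty}\leq Cs^{-1/8}$ and
\[
t^{\frac34}\int_0^t(t-s)^{-\frac12}s^{-\frac18-\frac34}\,ds=Ct^{\frac38}\,.
\]
Taking $t_1$ small, we can absorb the integral and infer that $\sup_{t\leq t_1}t^{3/4}|\rho(t)|_{6,0}\to0$.

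For $t_0>0$, the norms $\|u_N\|_{C^m}$ are uniformly bounded on $[t_0,t_1]$. The first term in \eqref{gron} is at most $C(t-t_0)^{-1/2}|\rho(t_0)|_{6,m-1}$. The singular Gr\"onwall inequality and induction on $m$ then give the convergence for $t\in(0,t_1]$.

In particular, $u_N(t_1)\to\bar u(t_1)$ in every $H^m$. Hence $u_N$ is uniformly smooth on $[t_1,T]$ for large $N$, and it is global if $\bar u$ is. A last application of \eqref{gron}, with $t_0=t_1$, completes the proof.
\end{proof}

\section{Reconnection at prescribed times}\label{S.times}

We prove Theorem~\ref{T1} in the first two steps and Corollary~\ref{C.knots} in the last two. We write $\cU_k:=\cU(v_k)$.

\subsubsection*{Step 1: The heat equation}

Let us first check that, for $\tau>0$, any $\curl A\in\cV$ can be approximated in $\|\cdot\|_r$ by fields $e^{\tau\De}w$ with $w\in\cV$. On the torus it suffices to truncate the Fourier series. On $\RR^3$, the field
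\[
F:=A-e^{\tau\De}A_*=(A-A_*)-\int_0^\tau e^{s\De}\De A_*\,ds
\]
satisfies $|\nabla^jF|\leq C_j\jx^{-5-j}$. Cutting $F$ off at radius $R$ thus changes its curl by $O(1/R)$ in $\|\cdot\|_r$. It remains to note that $e^{\tau\De}C_c^\infty$ is dense in the Schwartz space, because its closure contains all functions with Fourier transform in $C_c^\infty$.

We now construct, by downward induction on $k$, fields $w_k\in\cV$ such that
\begin{equation}\label{ind}
e^{\nu(T_j-T_k)\De}w_k\in\cU_j\qquad\text{for }k\leq j\leq n\,.
\end{equation}
Set $w_n:=v_n$. Given $w_{k+1}$, choose $w\in\cV$ with $e^{\nu(T_{k+1}-T_k)\De}w$ close to $w_{k+1}$. The heat semigroup is bounded in $\|\cdot\|_r$ and the sets $\cU_j$ are open, so $w$ satisfies \eqref{ind} for $j>k$.

Take $Q$ such that $w-v_k$ has a potential in $C_c^\infty(Q,\RR^3)$. By Theorem~\ref{T.dense}, there is $B\in C_c^\infty(Q,\RR^3)$, as small as we wish in $L^2$, such that $w_k:=w+\curl B\in\cU_k$. For each $\tau>0$ one has $\|e^{\tau\De}\curl B\|_r\leq C_{\tau,Q}\|B\|_{L^2}$. Hence the conditions with $j>k$ are preserved, and the induction is complete.

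\subsubsection*{Step 2: The nonlinear problem and the energy}

Let $\bar u$ be the solution with initial vorticity $cw_0$. For small $c$ it is global, $\|\bar u(0)\|_{L^2}<M$, and $\|\bar u\|_{C^r}\leq1$ on $[0,T_n]$. By \eqref{ind} and Lemma~\ref{L.weight}, we can fix $c$ so small that $c^{-1}\bar\om(T_k)\in\cU_k$ for all $k$.

Take $Q$ such that $w_0-v_0$ has a potential in $C_c^\infty(Q,\RR^3)$, and let $\chi\in C_c^\infty(Q)$ be nonzero. The divergence-free fields
\[
F_N:=\mu N^{-1}\curl(\chi\sin(Nx_3)\,e_1)
\]
tend weakly to $0$ in $L^{12}$, and we can choose $\mu$ so that $\|\bar u(0)+F_N\|_{L^2}\to M$. Theorem~\ref{T.dense} provides $B_N\in C_c^\infty(Q,\RR^3)$ with
\[
\|B_N-F_N\|_{L^{12}}<1/N\,,\qquad w_0+c^{-1}\curl B_N\in\cU_0\,.
\]
Then $q_N:=M/\|\bar u(0)+\PP B_N\|_{L^2}\to1$, and the datum $u_0:=q_N(\bar u(0)+\PP B_N)$ has norm $M$. For large $N$, Theorem~\ref{T.stab} shows that its solution is global and satisfies $(q_Nc)^{-1}\om(T_k)\in\cU_k$ for $k\geq1$. For $k=0$ this holds by construction. This is \eqref{main}, with $q_Nc$ in place of $c$.

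Stability with respect to the times follows from Lemma~\ref{L.weight}. If the datum is perturbed as in the statement, the new solution stays bounded in $H^{r+2}\subset C^r$ on $[0,T_n+1]$. Then \eqref{gron}, with $m=r$ and $t_0=0$, shows that the vorticity changes little in $|\cdot|_{6,r}$ on that interval. Theorem~\ref{T1} is proved.

\subsubsection*{Step 3: Fields with robust knots and links}

We use Moser's twist theorem \cite{Moser,Herman} in the following form. Suppose that, in a region with coordinates $(I,\vartheta,\phi)\in(I_-,I_+)\times\TT^2$, a field $v\in\cV$ has no zeros and its lines are given by
\[
dI/d\phi=0\,,\qquad d\vartheta/d\phi=\varrho(I)\,,
\]
where $\varrho(I_0)$ is a quadratic irrational and $\varrho'(I_0)\neq0$. If $r$ exceeds an absolute constant, any smooth curl that is $C^r$-close to $v$ in this region has an invariant torus, which is a graph close to $\{I=I_0\}$ and on which every line is dense. Indeed, its return map to $\{\phi=0\}$ is an exact perturbation of a twist map. We fix such an $r\geq7$.

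For odd $k$, choose disjoint neighborhoods of the components of $\cS_k$ with coordinates $(z,\phi)\in\{z\in\mathbb C:|z|<2\}\times\TT$, in which the component is $\{z=0\}$ or $\{|z|\leq1\}$. Put $I:=|z|^2/2$ and $\vartheta:=\arg z$. Let $v_k\in\cV$ have a potential that equals
\[
I\,d\vartheta-\big(\sqrt2\,I+\tfrac12I^2\big)\,d\phi
\]
on each set $\{|z|\leq\frac32\}$. There the lines satisfy $dI/d\phi=0$ and $d\vartheta/d\phi=\sqrt2+I$. The closed line $\{z=0\}$ is nondegenerate, so it persists by the implicit function theorem. The torus $\{|z|=1\}$ persists by the twist theorem. Since the elements of $\cD$ preserve volume, every field in $\cU(v_k,r,\de')$ has property~(1) of the corollary if $\de'$ is small.

On the torus, for even $k$ we take $v_k:=(2\pi)^{-3/2}(\sin x_3,\cos x_3,0)$, which is its own curl. By \cite[Lemma 4.2]{ELP}, a velocity that is close to this field in $H^7$ has no contractible vortex lines or tubes. Theorem~\ref{T1} now gives the corollary on $\TT^3$.

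\subsubsection*{Step 4: A field on $\RR^3$ without knots of small genus}

The corollary on $\RR^3$ follows in the same way from the next lemma, taking $v_k:=\curl A_*$ for even $k$. The lemma exploits that the orbits of flows like the Hopf flow link uniformly, a theme developed by Ghys~\cite{Ghys}.

\begin{lemma}
Given $g$, there are $A_*$ satisfying \eqref{tail} and $\de'>0$ with the following property. If $w$ is a smooth curl and $\|w-\curl A_*\|_r<\de'$, then no closed line or invariant solid torus of $w$ is a nontrivial knot of genus at most $g$.
\end{lemma}

\begin{proof}
On $S^3=\{|z_1|^2+|z_2|^2=1\}\subset\mathbb C^2$, put $I:=|z_2|^2$ and $\phi_i:=\arg z_i$. Consider the smooth 1-form
\[
\alpha:=\big(\sqrt2\,(1-I)-\mu h(I)\big)\,d\phi_1+I\,d\phi_2\,,
\]
where $\mu>0$ is small, $h\in C_c^\infty((0,1))$, $h'(\frac12)=0$ and $h''(\frac12)\neq0$. The lines of the kernel of $d\alpha$ keep $I$ constant and satisfy $d\phi_2/d\phi_1=\sqrt2+\mu h'(I)$.

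We identify $\RR^3$ with the complement of a point of $\{I=0\}$ by stereographic projection. After subtracting an exact form, $\alpha$ vanishes at that point. It then defines a field $A_*$ on $\RR^3$ that satisfies \eqref{tail}.

In the chart $y=x/|x|^2$, the 2-form associated with $\rho:=w-\curl A_*$ has components $\tilde\rho$ with
\[
|\tilde\rho|\leq C|x|^4|\rho|\leq C\de'|y|\,,\qquad|\nabla_y\tilde\rho|\leq C|x|^5|\rho|+C|x|^6|\nabla\rho|\leq C\de'\,.
\]
So $w$ extends to a 2-form on $S^3$ that is $C\de'$-close to $d\alpha$ in the Lipschitz norm. If $\de'$ is small in terms of $\mu$, the twist theorem gives an invariant torus $\Sigma_0$ near $\{I=\frac12\}$. It splits $S^3$ into two invariant unknotted solid tori, contained in $\{I<\frac23\}$ and $\{I>\frac13\}$.

In these solid tori we use the coordinates $(z,\phi)=(z_2,\phi_1)$ and $(z_1,\phi_2)$, respectively. The lines of $w$ then solve
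\[
dz/d\phi=i\varrho z+R(z,\phi)\,,
\]
where $\varrho=2^{\pm1/2}$ and $R$ is Lipschitz in $z$ with constant $\kappa\leq C(\mu+\de')$.

A closed line of minimal period $2\pi m$ is a closed braid with $m$ strands, and it is unknotted if $m=1$. Suppose that $m\geq2$. For $1\leq l<m$, the difference $z(\phi+2\pi l)-z(\phi)$ never vanishes, and the derivative of its argument differs from $\varrho$ by at most $\kappa$. Its winding number $n_l$ over $[0,2\pi m]$ therefore satisfies
\[
|n_l/m-\varrho|\leq\kappa\,.
\]
As $\varrho$ is irrational, this forces $m$ to be as large as we wish when $\kappa$ is small. The exponent sum of the braid is $e=\pm\sum_ln_l$. Bennequin's inequality~\cite{Bennequin} states that the genus $g'$ of a knot given by a closed $m$-braid satisfies $2g'-1\geq|e|-m$. Hence
\[
2g'-1\geq(\varrho-\kappa)\,m(m-1)-m\,,
\]
and $g'>g$ if $\mu$ and $\de'$ are small.

Finally, let $V$ be a knotted invariant solid torus. Its boundary is disjoint from $\Sigma_0$. Otherwise it would contain a dense line of $\Sigma_0$ and so coincide with $\Sigma_0$, which is unknotted. Thus $\pd V$ lies in one of the two solid tori and is transverse to the discs $\{\phi=\text{const}\}$. It meets each disc in circles, which the return map permutes cyclically, so they are not nested. The discs bounded by these circles sweep out an invariant solid torus. This must be $V$, because the exterior of a nontrivial knot is not a solid torus. By Brouwer's theorem, $V$ contains a closed line that crosses each of these discs once, and is therefore isotopic to its core. So the genus of $V$ exceeds $g$.
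\end{proof}

\section{Reconnection near arbitrary and generic data}\label{S.near}

\begin{proof}[Proof of Theorem~\ref{T2}]
Increasing $p$ in the perturbation step below, we can make the perturbations small in both $Y$ and $L^{12}$. By Theorem~\ref{T.dense}, there is a smooth datum close to $\bar u_0$ whose vorticity lies in $\cV\cap\cU_n$.

Suppose that we have a smooth datum $u^+$, with $\curl u^+\in\cV$ and $\|u^+-\bar u_0\|_Y<\de$, whose solution has vorticity in $\cU_{k+1},\dots,\cU_n$ at some times $0=T_{k+1}<\dots<T_n<\de$. By Lemma~\ref{L.weight}, we can replace $T_{k+1}$ by a small positive time. Theorem~\ref{T.dense} gives arbitrarily small fields $B$, supported in a fixed $Q$, with $\curl(u^++B)\in\cU_k$. By Theorem~\ref{T.stab}, the solution with datum $u^++\PP B$ retains the properties at the positive times $T_{k+1},\dots,T_n$. We conclude by induction. The last assertion follows by decreasing $\de$, since the data with global solutions form an open set.
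\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
For $v\in\cV$ and $m\geq1$, put $\cU:=\cU(v,m,1/m)$. Let $G(v,m)$ be the set of data in $Y_\sigma$ for which there is $t\in(0,1/m)$ such that, for all $\nu\in[1/m,m]$, the solution exists up to time $t$ and $\om(t)\in\cU$.

If $u_0$ is smooth and $\curl u_0\in\cU$, then any small enough $t>0$ has this property. The same $t$ works for all data in a $Y_\sigma$-neighborhood of $u_0$. This is because $[1/m,m]$ is compact and $\om(t)\in C^\infty$ depends continuously on $(u_0,\nu)$; the dependence on $\nu$ reduces to that on the datum and the time by scaling. By Theorem~\ref{T.dense}, $G(v,m)$ therefore contains a dense open set. The intersection of these sets, over all $m$ and all $v$ in a countable $C^\infty$-dense subset of $\cV$, is residual. Its elements have the desired property.

For the last assertion, recall that the helicity $\int u\cdot\om\,dx$ is a function of the vorticity that is invariant under $\cD$, and that it is continuous for $u\in H^{1/2}$. If $u_0\in H^{1/2}$, the solution is continuous in time with values in this space~\cite{FK}. So every limit $v$ of the fields $\Phi_j^*\om(t_j)$ has the helicity of $u_0$, while the helicity takes all real values on $\cV$.
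\end{proof}

\section{Reconnection along a prescribed path}\label{S.path}

In this section $\Omega=\TT^3$. To prove Theorem~\ref{T3} we replace the path by a polygon, and traverse each side by letting one wave decay. The wave has to be inserted in a frame $\Psi$ that has been distorted by the previous waves, so its wave fronts are curved and its natural decay rate varies from point to point. We correct this by superposing many harmonics.

\begin{lemma}\label{L.side}
Let $u^+\in Y_\sigma$ be smooth, let $\Psi$ be a diffeomorphism with $\det D\Psi=1$, and put $w:=\Psi^*\curl u^+$. Let $a$ be a smooth function such that $w_3\neq0$ on $\supp a$. For any $\de'>0$ and $m$, there are a smooth solution $u$ on an interval $[0,t_*]$ with $t_*<\de'$, a decreasing homeomorphism $\varsigma:[0,t_*]\to[0,1]$ and a continuous path $\Phi_t\in\cD$ with $\Phi_{t_*}=\id$, such that
\begin{gather}
\|\Phi_t^*\Psi^*\om(t)-w-\varsigma(t)\curl(a\,e_3)\|_r<\de'\qquad\text{on }[0,t_*]\,,\label{side1}\\
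\|u(0)-u^+\|_Y+\|u(t_*)-u^+\|_{H^m}<\de'\,.\label{side2}
\end{gather}
\end{lemma}

\begin{proof}
We may assume that $m\geq r+3$. Let $f:=x_3\circ\Psi^{-1}:\TT^3\to\TT$, which has no critical points, and $\kappa:=|\nabla f|\circ\Psi$. Take a smooth $\chi$ that equals $1$ on $\supp a$ and whose support $K$ lies in $\{w_3\neq0\}$. We use the fast time $\tau:=\ep^{-4}t$, restricted to
\[
0\leq\tau\leq\tau_*:=\log^2\ep\,,
\]
so that $t_*:=\ep^4\tau_*$.

\subsubsection*{Step 1: Choice of the wave}

Fix $\varphi\in C_c^\infty((1,2))$ with $\varphi\geq0$ and $\int\varphi=1$. For a large constant $\Lambda$, the functions $\ell_n:=(\kappa/\Lambda)\,\varphi(n\kappa/\Lambda)$ vanish unless $1\leq n\leq n_0$, for some finite $n_0$. Set
\[
b(\tau,x,\theta):=\sum_{n=1}^{n_0}e^{-\nu n^2\kappa^2\tau}\Big(\frac2n\,a\,w_3\,\ell_n\sin n\theta\;e_1+\chi\cos n\theta\;e_2\Big)\,.
\]
Then $\pd_\tau b=\nu\kappa^2\pd_\theta^2b$. With $\sigma:=2\nu\Lambda^2\tau$ and $g_\sigma(y):=\varphi(y)e^{-\sigma y^2}$, the Poisson summation formula gives
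\[
\frac{\av(b_2\,\pd_\theta b_1)}{w_3}=a\,\frac\kappa\Lambda\sum_{n\in\ZZ}g_\sigma\Big(\frac{n\kappa}\Lambda\Big)=a\sum_{l\in\ZZ}\widehat{g_\sigma}\Big(\frac{2\pi l\Lambda}\kappa\Big)\,.
\]
The functions $g_\sigma$, $\sigma\geq0$, are bounded in the Schwartz space. Hence the sum over $l\neq0$ tends to $0$ in $C^{r+1}(\TT^3)$ as $\Lambda\to\infty$, uniformly in $\sigma$. The remaining term is $a\,\gamma(\tau)$, where $\gamma(\tau):=\int g_\sigma\,dy$ does not depend on $x$ and decreases strictly from $1$ to $0$. We fix $\Lambda$ so that
\begin{equation}\label{poisson}
\Big\|\curl\Big(\Big(\frac{\av(b_2\,\pd_\theta b_1)}{w_3}-a\,\gamma(\tau)\Big)e_3\Big)\Big\|_r<\frac{\de'}2\qquad\text{for all }\tau\geq0\,.
\end{equation}

\subsubsection*{Step 2: An approximate solution}

Let $\cA$ be the algebra of smooth finite sums $F=\sum_nF_n(\tau,x)e^{in\theta}$ with the following properties. Each $x$-derivative of $F_0$ grows at most polynomially in $\tau$. For $n\neq0$, $F_n$ is supported in $\Psi(K)$ and each of its $x$-derivatives decays exponentially in $\tau$.

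We write $[F]_f:=F(\tau,x,\la f(x))$. Then $\ep^2\nabla[F]_f=[\nabla_\ep F]_f$, where
\[
\nabla_\ep:=\nabla f\,\pd_\theta+\ep^2\nabla_x\,.
\]
The operator $\De_\ep:=\nabla_\ep\cdot\nabla_\ep$ has leading term $|\nabla f|^2\pd_\theta^2$. So it is invertible on formal power series in $\ep$ whose coefficients lie in $\cA$ and have zero mean in $\theta$. For a vector-valued series $F=F_0+\widetilde F$, with $F_0=\av F$, define
\[
\PP_\ep F:=\PP F_0+\widetilde F-\nabla_\ep\De_\ep^{-1}\nabla_\ep\cdot\widetilde F\,.
\]

Consider the formal problem
\begin{equation}\label{formal}
\pd_\tau A=\nu\De_\ep A-\ep^2\,\nabla_\ep\cdot(\PP_\ep A\otimes\PP_\ep A)\,,\qquad A|_{\tau=0}=u^++\ep\,(\Psi^{-1})^*b|_{\tau=0}
\end{equation}
for $A=\sum_j\ep^jA^{(j)}$. At orders $0$ and $1$ it is solved by $A^{(0)}=u^+$ and $A^{(1)}=(\Psi^{-1})^*b$. For $j\geq2$ it reads
\[
\pd_\tau A^{(j)}-\nu|\nabla f|^2\pd_\theta^2A^{(j)}=F^{(j)}\,,\qquad A^{(j)}|_{\tau=0}=0\,,
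\]
where $F^{(j)}\in\cA$ is determined by $A^{(0)},\dots,A^{(j-2)}$. For each Fourier mode in $\theta$ this is a linear ODE in $\tau$, and its solution shows that $A^{(j)}\in\cA$.

Let $A^N$ and $V^N$ be the truncations at order $N$ of $A$ and $\PP_\ep A$, and set $U:=\PP[A^N]_f$. The following fields are given by profiles of size $\ep^{N-C_0}$ times a polynomial in $\tau$, with $C_0$ an absolute constant:
\begin{itemize}
\item the difference between $[A^N-V^N]_f$ and the sum of a gradient and a constant;
\item the divergence of $[V^N]_f$;
\item the error made by inserting $A^N$ and $V^N$ in \eqref{formal}, in place of $A$ and $\PP_\ep A$.
\end{itemize}
The mean of $[V^N]_f$ is smaller than any power of $\ep$, by nonstationary phase. Evaluating a profile at $\theta=\la f$ costs a factor $\ep^{-2}$ per derivative, and polynomials in $\tau\leq\tau_*$ are bounded by $C\ep^{-1}$. Therefore, given any $N'$, we can fix $N$ so large that
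\[
\|U-[V^N]_f\|_{H^{m+2}}\leq C\ep^{N'}\,,\qquad\|R\|_{H^m}\leq C\ep^{N'}
\]
on $[0,t_*]$, where $R:=\pd_tU-\nu\De U+\PP\Div(U\otimes U)$. In particular, $\|U\|_{C^j}\leq C\la^j$ for $j\leq m$.

\subsubsection*{Step 3: The exact solution}

Let $u$ be the solution with datum $U(0)$, and put
\[
E:=\sum_{j\leq m}\la^{-2j}\|\nabla^j(u-U)\|_{L^2}^2\,.
\]
We subtract the equations for $u$ and $U$, integrate the quadratic terms by parts, and absorb one derivative with the viscous term. The bounds for $U$ and the product estimate $\|\nabla^j(F\otimes F)\|_{L^2}\leq C\|F\|_{L^\infty}\|\nabla^jF\|_{L^2}$ give
\[
\frac{dE}{dt}\leq C\big(1+\|u-U\|_{L^\infty}^2\big)E+C\|R\|_{H^m}^2\,.
\]
Since $E(0)=0$ and $\|u-U\|_{L^\infty}\leq C\la^mE^{1/2}$, a continuity argument shows that, for $N'>2m$ and small $\ep$, $u$ is smooth on $[0,t_*]$ and
\begin{equation}\label{close}
\|u-U\|_{H^m}\leq C\ep^{N'-2m}\,.
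\end{equation}

At $\tau=\tau_*$, the oscillating part of $A^N$ is smaller than any power of $\ep$, and its mean part tends to $u^+$ in $C^\infty$. Also, $\|u(0)-u^+\|_Y\leq C\ep^{1-2\beta}$. This proves \eqref{side2}.

\subsubsection*{Step 4: Straightening the vortex lines}

We can write
\[
\Psi^*[A^N]_f=\bar A(\tau)+\ep[\tilde b(\tau)]\,,
\]
where $\tilde b$ is supported in $K\times\TT$ and $\av\tilde b=0$. As $\ep\to0$, we have $\bar A\to\Psi^*u^+$ and $\tilde b-b\to0$ in $C^\infty$, uniformly in $\tau\leq\tau_*$.

Multiply $\tilde b$ by a continuous function of $\tau$, with values in $[0,1]$, that equals $1$ for $\tau\leq\tau_*/2$ and vanishes at $\tau_*$. This changes $\tilde b$ by less than any power of $\ep$. Apply Proposition~\ref{P.normal} to $\bar A(\tau)$ and this profile. We obtain a continuous path $\Phi_t\in\cD$ with $\Phi_{t_*}=\id$.

Choose $N'>2m+L$. By \eqref{nf2} and \eqref{close}, the errors due to the cutoff and to $u-U$ still tend to $0$ in $\|\cdot\|_r$ after taking the curl and applying $\Phi_t^*\Psi^*$. Hence \eqref{nf1} and \eqref{poisson} yield
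\[
\|\Phi_t^*\Psi^*\om(t)-w-\gamma(\tau)\curl(a\,e_3)\|_r<\tfrac12\de'+o(1)
\]
uniformly on $[0,t_*]$. As $\gamma(\tau_*)\to0$, the bound \eqref{side1} holds for small $\ep$ with $\varsigma:=(\gamma(\tau)-\gamma(\tau_*))/(1-\gamma(\tau_*))$.
\end{proof}

The lemma remains true if $a\,e_3$ is replaced by $a\,k$ and $w_3$ by $k\cdot w$, where $k\in\ZZ^3$ is primitive. Indeed, take $S\in SL_3(\ZZ)$ with $S^Tk=e_3$, apply the lemma to $\Psi\circ S$ and $a\circ S$, and replace $\Phi_t$ by $S\circ\Phi_t\circ S^{-1}$.

\begin{proof}[Proof of Theorem~\ref{T3}]
Any three of the primitive vectors $k_l:=(1,l,l^2)$, $0\leq l\leq4$, are linearly independent. Since $v(s)$ has no zeros, there is $c_0>0$ such that, at each point $(s,x)$, at least three of the numbers $|k_l\cdot v|$ are larger than $3c_0$. Let $\chi\geq0$ be a smooth function that vanishes on $[-2c_0,2c_0]$ and equals $1$ outside $(-3c_0,3c_0)$. The matrix
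\[
G:=\sum_l\chi(k_l\cdot v(s))\,k_lk_l^T
\]
is uniformly positive definite. Hence, for each $s$, any smooth field $F$ can be decomposed as
\[
F=\sum_la_l\,k_l\,,\qquad a_l:=\chi(k_l\cdot v(s))\,k_l\cdot G^{-1}F\,.
\]
Here $\|a_l\|_{C^{r+1}}\leq C\|F\|_{C^{r+1}}$ uniformly in $s$, and $|k_l\cdot v(s)|\geq2c_0$ on $\supp a_l$.

We apply this to the increments of the velocity of $v(s)$ along a fine partition of $[0,1]$, adding the five terms one at a time. This gives a piecewise linear path $\tilde v$ with $\|\tilde v(s)-v(s)\|_r<\de/2$, whose consecutive vertices $\tilde v_0,\dots,\tilde v_J$ satisfy
\[
\tilde v_{j-1}-\tilde v_j=\curl(a^j\,k^j)\,,\qquad|k^j\cdot\tilde v_j|\geq c_0\quad\text{on }\supp a^j\,,
\]
where each $k^j$ is one of the vectors $k_l$. Fix $\de_0>0$ with $(J+1)\de_0<\min\{\de/2,c_0/20\}$.

We claim that, for $j=J,\dots,0$, there is a smooth solution that follows the part of $\tilde v$ from $\tilde v_j$ to $\tilde v_J$ in the sense of the theorem, and for which the error, the duration and the distance of the datum to $\bar u_0$ are all less than $(J-j+1)\de_0$. For $j=J$ the duration is zero, and the claim is Theorem~\ref{T.dense}.

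Suppose that it holds for $j$. Let $u^+$ be the datum and $\Psi$ the diffeomorphism at time $0$. Since $|k^j|<20$, the field $w:=\Psi^*\curl u^+$ satisfies $k^j\cdot w\neq0$ on $\supp a^j$. By Lemma~\ref{L.side} there is a solution that follows the side from $\tilde v_{j-1}$ to $\tilde v_j$, with diffeomorphisms $\Psi\circ\Phi_t$ and error at most $\|w-\tilde v_j\|_r+\de'$. At time $t_*$ the diffeomorphism is $\Psi$, and the velocity is $\de'$-close to $u^+$ in $H^m$. Take $m=r+3$ and $\de'$ small. By continuous dependence, after time $t_*$ the new solution stays so close to the old one that we can use the old diffeomorphisms, at the cost of an additional error less than $\de_0$. This proves the claim for $j-1$.

The case $j=0$ is the theorem. Global existence follows as in Theorem~\ref{T2}.
\end{proof}

\section{Conclusions}\label{S.concl}

The amplitude $\la^{-1/2}$ of our waves is dictated by helicity. Such a wave has $H^{1/2}$ norm of order one, and when it decays it can take away helicity of order one. This is why Theorems~\ref{T2} and~\ref{T3} can prescribe circulations and helicity regardless of $\nu$. It is also why both fail for $\beta=\frac12$: a datum close to $\bar u_0$ in $H^{1/2}$ has nearly the helicity of $\bar u_0$.

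The strongest statement one could hope for is that every path of vorticities is realized with its given time parametrization and with $c=1$. We have not proved this, and our results fall short of it in two respects.

First, we prescribe either the times or the size of the vorticity, but not both. In Theorem~\ref{T1} the constant $c$ is small because we solve the heat equation backwards, and, as in~\cite{ELP}, the solution is small from time $T_1$ on. In Theorems~\ref{T2} and~\ref{T3} there is no smallness, but the successive changes take place on widely separated time scales.

Second, the path in Theorem~\ref{T3} is periodic in space and has no zeros. Zeros are harmless in the other theorems because, in the norm of $Y$, a wave can be cut off near the surface where the denominator of \eqref{drift} vanishes. This is not possible when the vorticity has to be controlled in $C^r$ at all intermediate times.

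\end{document}
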